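\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\numberwithin{equation}{section}

\newcommand{\nc}{\newcommand}
\nc{\on}{\operatorname}
\nc{\BC}{\mathbb C} \nc{\BR}{\mathbb R} \nc{\BZ}{\mathbb Z} \nc{\BV}{\mathbb V}
\nc{\fa}{\mathfrak a} \nc{\fb}{\mathfrak b} \nc{\fc}{\mathfrak c}
\nc{\fg}{\mathfrak g} \nc{\fh}{\mathfrak h} \nc{\fk}{\mathfrak k}
\nc{\fl}{\mathfrak l} \nc{\fm}{\mathfrak m} \nc{\fn}{\mathfrak n}
\nc{\fq}{\mathfrak q} \nc{\fs}{\mathfrak s} \nc{\fw}{\mathfrak w}
\nc{\fZ}{\mathfrak Z}
\nc{\CA}{\mathcal A} \nc{\CD}{\mathcal D} \nc{\CK}{\mathcal K}
\nc{\CS}{\mathcal S} \nc{\CU}{\mathcal U} \nc{\CW}{\mathcal W}
\nc{\CY}{\mathcal Y} \nc{\sL}{\mathsf L}
\nc{\hg}{\widehat{\fg}_{\on{crit}}}
\nc{\tU}{\widetilde U}
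\nc{\Mod}{\hg\text{-mod}}
\nc{\ppart}{(\!(t)\!)}
\nc{\Op}{\on{Op}_{\check\fg}(\mathcal D^\times)}
\nc{\Fun}{\on{Fun}} \nc{\ad}{\on{ad}} \nc{\Ad}{\on{Ad}}
\nc{\gr}{\on{gr}} \nc{\act}{\on{act}}
\nc{\one}{\mathbf 1} \nc{\ep}{\epsilon}
\nc{\crho}{\check\rho} \nc{\cla}{\check\lambda}
\nc{\step}[1]{\medskip\noindent{\bf Step #1.}}

\begin{document}

\title{Irreducibility and primitive ideals at the critical level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for every oper on the punctured disc, with an arbitrary
singularity, the category of critical level Kac-Moody modules with the
corresponding central character is irreducible under the action of the
loop group. It follows that the annihilator of every non-zero module in
this category is topologically generated by central elements, and that
the primitive spectrum of the completed enveloping algebra at the
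critical level is the space of opers.
\end{abstract}

\maketitle

\section*{Introduction}

The local geometric Langlands correspondence of Frenkel and Gaitsgory
\cite{FG1} attaches to a local system on the punctured disc a category
with an action of the loop group. This category consists of modules over
an affine Kac-Moody algebra at the critical level, and it is meant to
take the place of an irreducible representation of a $p$-adic group. In
this paper we prove that these categories are irreducible, whatever the
ramification of the local system. We then use this to find the primitive
ideals of the completed enveloping algebra at the critical level.

\subsection{}
Let $\fg$ be a simple Lie algebra, $G$ the corresponding simply-connected
group, and $\tU$ the completed enveloping algebra of $\hg$. By the
theorem of Feigin and Frenkel \cite{FF,F}, the center $\fZ$ of $\tU$ is
the algebra of functions on the space $\Op$ of opers for the Langlands
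dual Lie algebra. An oper $\chi$ thus defines the category $\Mod_\chi$ of
smooth modules with central character $\chi$. This is the category that
is attached in \cite{FG1} to the local system underlying $\chi$.

The group $G\ppart$ acts on $\Mod_\chi$ by twisting. Call a full
subcategory {\it stable} if it is closed under subquotients, direct sums,
and twists by algebraic families of elements of $G\ppart$. Our first main
result, Theorem \ref{irred}, says that {\it for every $\chi$, the only
stable subcategories of $\Mod_\chi$ are zero and $\Mod_\chi$ itself}.

Thus any one non-zero module, for instance a Wakimoto module, generates
the whole category. The main step in the proof is to show that every
non-zero stable subcategory is generic, in the sense that it contains a
Whittaker module.

\subsection{}
The corresponding statement for $\fg$ itself is false, since
finite-dimensional representations form a stable subcategory.
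Accordingly, $U(\fg)$ has several primitive ideals over a regular
integral central character, see \cite{Du}. At a positive integral level
the integrable modules play a similar role.

Our second main result, Theorem \ref{prim}, says that nothing of this
kind happens at the critical level. The annihilator in $\tU$ of any
non-zero object of $\Mod_\chi$ is topologically generated by $\ker\chi$,
and we obtain a homeomorphism
$$\on{Prim}(\tU)\simeq \Op.$$
In particular, all irreducible highest weight modules and all Wakimoto
modules with a given central character have the same annihilator.

\subsection{}
Let us recall what was known. For an oper without singularity the
category $\Mod_\chi$ is described by a localization theorem. It was
conjectured in \cite{FG1}, and proved for Iwahori-equivariant objects in
\cite{FG2}, in rank one by Raskin \cite{R2}, and in general by Raskin and
Yang \cite{RY}. The place of Wakimoto modules in this picture is the
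subject of \cite{FG3}. For opers with a nilpotent singularity the
Iwahori-equivariant objects are described in \cite{FG4}. Raskin
\cite{R2} also showed that a category acted on by $PGL_2\ppart$ is
generated by its Whittaker and Iwahori-monodromic objects.

Much less is known about irregular opers. Yang \cite{Ya} related the
slope of $\chi$ to the depth of the category. Yi \cite{Yi} found the
central characters of the modules induced from toral types, and raised
the question of whether $\Mod_\chi$ is induced from such a module. To our
knowledge, irreducibility was not known for any irregular oper.

Ideals in the uncompleted enveloping algebra were studied by Chari
\cite{Ch} and by Biswal and Sierra \cite{BS}, who proved that this
algebra is simple at every non-zero level. It does not contain $\fZ$, and
their theorem does not determine the ideals of $\tU$.

\subsection{}
The proof follows an eigenvector of an open subalgebra of $\fg\ppart$
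along a path in an apartment. The path has three parts.

First we descend to depth zero in a twisted Levi subalgebra
$\fl\subset\fg\ppart$. Here we adapt to $\hg$-modules the arguments of Moy
and Prasad \cite{MP}, Kim \cite{Kim} and Fintzen \cite{Fi}, using the
subgroups of Yu \cite{Yu}. The first step of the descent is an abelian
counterpart of \cite{Ya}.

The level enters in the second part. At depth zero an eigenvector has a
weight, which jumps when we cross a wall, and some walls can be crossed
in one direction only. We show that at the critical level a suitably
corrected weight does not change at all. Hence we can travel arbitrarily
far in the direction of this weight, and arrive at a special point with
an irreducible Verma module. For $\fl=\fg\ppart$ this is the numbers game
of Mozes \cite{Mo}, in the looping case studied in \cite{GSS}. The same
cancellation makes Wakimoto modules invariant under convolution with
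translations (\cite{FG3}, Sect.~2).

Finally, we climb back from $\fl$ to $\fg\ppart$ through regular elements.
We use Kostant slices for this, as DeBacker and Reeder \cite{DR} do for
$p$-adic groups. The path ends at the compact approximations to the
Whittaker model introduced by Rodier \cite{Ro} and Raskin \cite{R1}.

\subsection{}
All our statements concern abelian categories, and we do not prove their
derived analogs. Among the closed ideals of $\tU$ we determine only those
that are intersections of primitive ones.

The paper is organized as follows. In Sect.~\ref{statement} we state the
results and reduce them to two assertions about Whittaker modules. The
first of these is proved in Sect.~\ref{whittaker}. In Sect.~\ref{types}
we set up the tools for the second, and Sects.~\ref{descent}, \ref{walk}
and \ref{ascent} carry out the three parts of the argument above.

\section{Statement of the results} \label{statement}

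\subsection{Recollections} \label{center}
We work over $\BC$. Fix Cartan and Borel subalgebras
$\fh\subset\fb=\fh\oplus\fn$ and a principal triple
$(p_1,2\crho,p_{-1})$ with $p_1\in\fn$. Let $(\,,\,)$ be the Killing
form. For $a,b\in\fg\ppart$ let $\langle a,b\rangle$ be the constant term
of $(a,b)$. We use this pairing to view elements of $\fg\ppart$ as linear
functionals.

Let $U$ be the enveloping algebra of $\hg$ with the central element set
equal to $1$, so that in $U$
$$[at^j,bt^k]=[a,b]t^{j+k}-\tfrac{j}{2}\,\delta_{j,-k}\,(a,b),
\qquad a,b\in\fg.$$
Let $\Mod$ be the category of smooth $U$-modules, i.e., those in which
every vector is killed by some $t^n\fg[[t]]$. Set
$\BV_n=U/U\cdot t^n\fg[[t]]$ and $\tU=\varprojlim\BV_n$.

Let $P_i$ be homogeneous generators of $\Fun(\fg)^G$, of degrees $d_i$.
We will use the Feigin-Frenkel theorem in the following form (see
\cite{F}, Ch.~3 and 4, and \cite{BD}, Sect.~3.7). There are central
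elements $S_{i,k}\in\tU$, $k\in\BZ$, such that
$$\fZ=\varprojlim\fZ_n,\qquad \fZ_n=\BC[S_{i,k}]/(S_{i,k},\ k>d_i(n-1)).$$
The element $S_{i,k}$ is a convergent sum of products of at most $d_i$
factors $at^j$, whose exponents add up to $k$. The terms with $d_i$
factors have as their symbol the coefficient of $t^{-k}$ in $P_i(\xi)$,
$\xi\in\fg\ppart$. Opers are the continuous characters $\chi$ of $\fZ$.
For a module $M$ we write $M_\chi=M/\ker\chi\cdot M$.

\subsection{Gradings}
Let $\fh_\BR$ be the real span of the coroots. A point $x\in\fh_\BR$
defines a grading of $\fg\ppart$ in which $\fg_\alpha t^k$ has degree
$\alpha(x)+k$ (we allow $\alpha=0$). We denote the component of degree
$s$ by $\fg_{x,s}$, and the closed spans of the components of degrees
$\geq s$ and $>s$ by $\fg_{x,\geq s}$ and $\fg_{x,>s}$. The same notation
is used for graded subspaces.

Evaluation $a\mapsto\bar a$ at $t=1$ identifies $\fg_{x,s}$ with the
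$e^{2\pi is}$-eigenspace of $\theta_x=\exp(2\pi i\ad x)$ on $\fg$. We call
a homogeneous element $a$ semi-simple, nilpotent or regular if $\bar a$
is so. The Jordan components of a homogeneous element are homogeneous.

Let $P_x\subset G\ppart$ be the parahoric subgroup with the Lie algebra
$\fg_{x,\geq0}$. The formula
\begin{equation} \label{splitting}
\sigma_x(a)=a+\tfrac12\langle x,a\rangle
\end{equation}
defines a $P_x$-equivariant Lie algebra homomorphism
$\fg_{x,\geq0}\to U$. On $\fg_{x,>0}$ it is the tautological map. For a
coweight $\cla$, conjugation by $t^{\cla}$ lifts to an automorphism of
$U$. It transforms the grading and the splitting attached to $x$ into
those attached to $x-\cla$.

\subsection{Stable subcategories}
For a module $M$ let $\act^*_{P_x}(M)=\Fun(P_x)\otimes M$ be the space of
algebraic functions $\phi:P_x\to M$, with the action
$$(u\phi)(p)=\Ad_p(u)\phi(p),\qquad u\in U.$$
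This is the universal twist of $M$ by elements of $P_x$. A full
subcategory $\CS\subset\Mod$ is called {\it stable} if it is closed under
isomorphisms, subquotients, direct sums, and the functors $\act^*_{P_x}$
for all $x$.

The twist of $M$ by a point of $P_x$ is a quotient of $\act^*_{P_x}(M)$.
Since the subgroups $P_x$ generate $G\ppart$, a stable subcategory is
closed under twists by all points of $G\ppart$. For a coweight $\cla$, the
twist of $\CS$ by $t^{\cla}$ is again stable, and it depends only on the
class of $\cla$ modulo the coroot lattice.

\begin{lem} \label{ideal stable}
Let $J\subset\tU$ be a closed two-sided ideal. The modules killed by $J$
form a stable subcategory, which is non-zero if $J\neq\tU$. In
particular, $\Mod_\chi$ is stable.
\end{lem}

\begin{proof}
For $s>0$ the connected group $P_x$ acts algebraically on
$U/U\fg_{x,>s}$. The image of $J$ is preserved by commutators with
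$\fg_{x,\geq0}$, and hence by $P_x$. Since $J$ is closed, it is preserved
by $P_x$, which gives the first assertion. The quotient of $\BV_n$ by the
image of $J$ is killed by $J$, and these quotients all vanish only if
$J=\tU$.
\end{proof}

\begin{thm} \label{irred}
For every $\chi\in\Op$ the category $\Mod_\chi$ is non-zero, and it has no
stable subcategories other than zero and itself.
\end{thm}

Let $J_\chi$ be the closure of $\tU\cdot\ker\chi$. By a {\it primitive}
ideal we mean the annihilator in $\tU$ of an irreducible smooth module.
We give the set $\on{Prim}(\tU)$ of such ideals the Jacobson topology. We
give $\Op$ the Zariski topology, whose closed sets are the zero loci of
subsets of $\fZ$.

\begin{thm} \label{prim} \hfill

\noindent{\em (1)} The annihilator of every non-zero object of
$\Mod_\chi$ is $J_\chi$. The algebra $\tU/J_\chi$ has no closed two-sided
ideals other than zero and itself.

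\smallskip
\noindent{\em (2)} The map $\chi\mapsto J_\chi$ is a homeomorphism
$\Op\to\on{Prim}(\tU)$.

\smallskip
\noindent{\em (3)} Every intersection of primitive ideals is
topologically generated by its intersection with $\fZ$.
\end{thm}

\subsection{Whittaker modules}
For $n\geq2$ set
$$\fw_n=\fn[[t]]+t^n\fg[[t]],\qquad \psi_n=p_{-1}t^{1-n}.$$
Then $\psi_n$ is a character of $\fw_n$. Let $\CW_n$ be the $U$-module
induced from it. Up to conjugation these are the modules studied in
\cite{R1}. Both theorems will be deduced from the next two statements.

\begin{prop} \label{whit}
Let $n\geq2$.

\smallskip
\noindent{\em (1)} The center acts on $\BV_n$ through $\fZ_n$, and $\BV_n$
is a free $\fZ_n$-module.

\smallskip
\noindent{\em (2)} Assume that $\chi(S_{i,k})=0$ for $k\geq d_i(n-1)$.
Then $\CW_{n,\chi}$ is non-zero and irreducible, and $\BV_{n,\chi}$ embeds
into $\act^*_{G[[t]]}(\CW_{n,\chi})$.
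\end{prop}

\begin{thm} \label{generic}
Let $\CS\subset\Mod$ be a non-zero stable subcategory. For every
sufficiently large $n$ there is a coweight $\cla$ such that the twist of
$\CS$ by $t^{\cla}$ contains a non-zero quotient of $\CW_n$.
\end{thm}

\subsection{Proof of Theorem \ref{irred}}
Any $\chi$ satisfies the assumption of Proposition \ref{whit}(2) for all
large $n$. Hence $\Mod_\chi\neq0$.

Let $\CS\subset\Mod_\chi$ be non-zero and stable. There are finitely many
coweights modulo the coroot lattice, so one $\cla$ serves for infinitely
many $n$ in Theorem \ref{generic}. Twisting by $t^{\cla}$ is an
equivalence of $\Mod_\chi$ with some $\Mod_{\chi'}$, so we may assume that
$\cla=0$. Then for infinitely many $n$ the category $\CS$ contains
$\CW_{n,\chi}$, and therefore $\BV_{n,\chi}$. Every object of $\Mod_\chi$
is a quotient of a direct sum of these modules. \qed

\subsection{Proof of Theorem \ref{prim}}
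Let $J\neq\tU$ be a closed two-sided ideal containing $J_\chi$. By Lemma
\ref{ideal stable} and Theorem \ref{irred}, it kills all the modules
$\BV_{n,\chi}$. Hence $J\subset J_\chi$. Since annihilators of smooth
modules are closed, this proves (1).

An irreducible smooth module has countable dimension, so it has a central
character by Schur's lemma. Every $\Mod_\chi$ contains an irreducible
module, namely a quotient of a cyclic one. Thus the map in (2) is
bijective.

By Proposition \ref{whit}(1), any $\fZ_n$-linear map $\BV_n\to\fZ_n$ lifts
to a $\fZ_{n+1}$-linear map $\BV_{n+1}\to\fZ_{n+1}$, and hence to a
continuous $\fZ$-linear map $\phi:\tU\to\fZ$. Apply this to the
coordinates with respect to a basis of $\BV_n$. We find that for a closed
ideal $I\subset\fZ$, an element $u$ lies in the closure of $\tU I$ if and
only if $\phi(u)\in I$ for all such $\phi$.

This criterion is compatible with intersections, which proves (3). It
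also shows that for any subset $J\subset\tU$, the set of $\chi$ with
$J\subset J_\chi$ is the zero locus of the elements $\phi(u)$, $u\in J$.
Taking $J\subset\fZ$ we obtain every Zariski closed set. This proves (2).
\qed

\section{Whittaker modules} \label{whittaker}

In this section we prove Proposition \ref{whit}.

\subsection{} \label{jets}
Let $\fc=\fg/\!/G$, and let $\pi:\fg[[t]]\to\fc[[t]]$ be the map of jet
schemes. We grade functions on jet schemes so that a coefficient of $t^j$
has degree $j$. We need two results of Eisenbud and Frenkel \cite{EF},
based on a theorem of Musta\c t\u a:

\begin{itemize}
\item $\Fun(\fg[[t]])$ is a free graded module over $\Fun(\fc[[t]])$.
\item The scheme $\pi^{-1}(0)$ is reduced and irreducible.
\end{itemize}

We also use Kostant's theorems \cite{Ko1,Ko2} that
$p_{-1}+\fg^{p_1}\to\fc$ is an isomorphism, and that $\exp(\fn)$ acts
freely on $p_{-1}+\fb$ with the section $p_{-1}+\fg^{p_1}$.

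\subsection{Proof of Proposition \ref{whit}} \hfill

\step1
Filter $U$ by giving $at^k$ the degree $n-1-k$. Commutators lower this
filtration, since $n\geq2$. By the PBW theorem the induced filtrations on
$\BV_n$ and $\CW_n$ begin in degree $0$. After identifying
$t^{1-n}\fg[[t]]$ with $\fg[[t]]$, we have
$$\gr\BV_n=\Fun(\fg[[t]]),\qquad \gr\CW_n=\Fun(\CY),\qquad
\CY=p_{-1}+\fb[[t]]+t^n\fg[[t]].$$
For $k\geq0$ the operator $\ad(at^k)$ lowers the filtration by $k$. The
adjoint coaction $\BV_n\to\Fun(G[[t]])\otimes\BV_n$ preserves
filtrations. Both induce the natural maps on $\Fun(\fg[[t]])$, because
the terms coming from the central extension have smaller degree.

By Sect.~\ref{center}, the element $S_{i,k}$ raises the filtration by
$j=d_i(n-1)-k$. It acts by zero if $j<0$, and otherwise its symbol is the
coefficient of $t^j$ in $P_i$. So $\fZ$ acts through $\fZ_n$, and
$\gr\fZ_n=\Fun(\fc[[t]])$. Lifting a homogeneous basis of $\gr\BV_n$ over
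$\gr\fZ_n$, we obtain (1).

\step2
We claim that $\Fun(\CY)$ is a polynomial algebra over $\Fun(\fc[[t]])$
on homogeneous generators. Let $\fn^-$ be opposite to $\fn$. We have
$$\CY=(p_{-1}+\fb)[[t]]\times t^n\fn^-[[t]]
\simeq\fc[[t]]\times\exp(\fn)[[t]]\times t^n\fn^-[[t]].$$
A component of $\pi$ of degree $j$ differs from the corresponding
coordinate on the first factor by a polynomial in the coordinates on the
last factor and in coordinates of degree $\leq j-n$. So the components of
$\pi$ can replace the coordinates on the first factor.

Lifting a basis again, we find that for $\chi$ as in (2)
$$\gr\CW_{n,\chi}=\Fun(\CY_0),\qquad \CY_0=\CY\cap\pi^{-1}(0).$$
The scheme $\CY_0$ is an affine space. In particular, $\CW_{n,\chi}\neq0$.

\step3
The group $\exp(\fw_n)$ acts transitively on $\CY_0$. Indeed, any point
of $\CY_0$ is conjugate under $\exp(\fn)[[t]]$ to one congruent to
$p_{-1}$ modulo $t^n$. Since $\fg=[\fg,p_{-1}]\oplus\fg^{p_1}$, successive
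conjugations by $\exp(t^k\fg)$, $k\geq n$, move it into
$p_{-1}+\fg^{p_1}[[t]]$. This slice meets $\pi^{-1}(0)$ only at $p_{-1}$.

The same pro-unipotent group acts on $\CW_{n,\chi}$ by conjugation, with
$a\in\fw_n$ acting as $a-\psi_n(a)$. Hence a non-zero submodule contains a
non-zero invariant vector. The symbol of this vector is an invariant
function on $\CY_0$, so it is constant, and the vector is a multiple of
the generator. Thus $\CW_{n,\chi}$ is irreducible.

\step4
Let $w$ be the generator of $\CW_{n,\chi}$. The formula
$u\mapsto(p\mapsto\Ad_p(u)w)$ defines a filtered homomorphism
$\BV_{n,\chi}\to\act^*_{G[[t]]}(\CW_{n,\chi})$. The space
$\gr\BV_{n,\chi}$ is a quotient of $\Fun(\pi^{-1}(0))$, and the composition
$$\Fun(\pi^{-1}(0))\twoheadrightarrow\gr\BV_{n,\chi}\to
\Fun(G[[t]]\times\CY_0)$$
is the pull-back under the action map. The image of the action map
contains the jets of the regular nilpotent orbit, which form a non-empty
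open subset of $\pi^{-1}(0)$. By Sect.~\ref{jets} the composition is
injective. Hence so is our homomorphism. \qed

\section{Types} \label{types}

The rest of the paper is devoted to Theorem \ref{generic}. We fix a
non-zero stable subcategory $\CS$.

\subsection{}
A {\it type} is a pair $(\fk,\psi)$, where $\fk$ is an open subalgebra of
some $\fg_{x,>0}$ and $\psi$ is a continuous character of $\fk$. We say
that it {\it occurs} if some object of $\CS$ contains a non-zero
$(\fk,\psi)$-eigenvector. This property is preserved by restriction to an
open subalgebra. It is also preserved by conjugation by $P_x$ and by
$t^{\cla}$, for $\cla$ in the coroot lattice.

Let $H\subset P_x$ be a connected closed subgroup that preserves
$(\fk,\psi)$, and whose Lie algebra $\fq$ contains $\fk$. The algebra
$$\CU=U(\fq)/(a-\psi(a),\ a\in\fk)$$
acts on $(\fk,\psi)$-eigenvectors via $\sigma_x$.

\begin{lem} \label{bimodule}
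Let $v\neq0$ be a $(\fk,\psi)$-eigenvector in $M\in\CS$. There is an object
$N\in\CS$, generated by a non-zero eigenvector $\one$, with a right action
of $\CU$ by endomorphisms and a compatible algebraic action of $H$ fixing
$\one$. For $u\in\CU$ we have $u\one=\one u$, and this vector is zero if and
only if $u$ kills $\CU v$.
\end{lem}

\begin{proof}
The module induced from $(\fk,\psi)$ carries a right action of $\CU$ and an
action of $H$ by conjugation. Map it to $\Fun(H)\otimes M$ by
$u\mapsto(p\mapsto\Ad_p(u)v)$, and let $N$ be the image. The target is a
quotient of $\act^*_{P_x}(M)$, so $N\in\CS$.

The kernel is an $H$-invariant submodule. It is preserved by the right
action, since $ua=au-[a,u]$. The annihilator of $\one$ in $\CU$ is the
largest $H$-invariant subspace of the annihilator of $v$. A left ideal of
$\CU$ is $H$-invariant if and only if it is two-sided, so this subspace is
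the annihilator of $\CU v$.
\end{proof}

\subsection{} \label{schur}
We will combine this lemma with the following remark. Let
$R\subset\CU$ be a commutative subalgebra whose right action descends to a
non-zero quotient $N'$ of $N$. The cyclic $U\otimes R$-module $N'$ has an
irreducible quotient, which has countable dimension. By Schur's lemma $R$
acts on it by a character. This quotient lies in $\CS$, and the image of
$\one$ in it is a non-zero eigenvector of $R$.

\begin{cor} \label{extension}
Let $\fk\subset\fk'\subset\fg_{x,>0}$ be open subalgebras, and assume that
$[\fk',\fk']\subset\ker\psi\subset\fk$. If $(\fk,\psi)$ occurs, then so does
$(\fk',\psi')$ for some extension $\psi'$ of $\psi$.
\end{cor}

\begin{proof}
Take $H=\exp(\fk')$ and $R=\CU$.
\end{proof}

\subsection{Levi data}
Consider a point $x_0\in\fh_\BR$, numbers $r_1>\dots>r_d>0$, and commuting
non-zero semi-simple elements $X_j\in\fg_{x_0,-r_j}$. We allow $d=0$ and
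put $r_0=\infty$. Let $\fl^i\subset\fg\ppart$ be the centralizer of
$X_1,\dots,X_i$. We call these data a {\it Levi datum} if $\fh\cap\fl^i$ is
a Cartan subalgebra of the reductive Lie algebra $\fl^i_{x_0,0}$ for every
$i$. Set
$$X=\sum_jX_j,\quad \fl=\fl^d,\quad \fa=\fh\cap\fl,\quad
\fa_\BR=\fa\cap\fh_\BR,\quad \CA=x_0+\fa_\BR.$$

The subspace $\fa$ is cut out by roots, so the coroot lattice meets
$\fa_\BR$ in a lattice $\Lambda$ of full rank. Conjugation by $t^{\cla}$,
$\cla\in\Lambda$, fixes all $X_j$ and acts on $\CA$ by translation. For
every $x\in\CA$ the element $X_j$ has degree $-r_j$, and $\fa$ is a Cartan
subalgebra of $\fl_{x,0}$. Let $\sL_x\subset P_x$ be the connected reductive
subgroup with the Lie algebra $\fl_{x,0}$. It fixes all $X_j$.

Let $\bar\fl\subset\fg$ be the centralizer of the elements $\bar X_j$. This
is a $\theta_x$-invariant Levi subalgebra. Regularity of an element of
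$\fl$ will always refer to $\bar\fl$. By the graded Jacobson-Morozov
theorem \cite{V}, a nilpotent element $e\in\fl_{x,-s}$ is part of an
$\mathfrak{sl}_2$-triple $(e,h,f)$ with $h\in\fl_{x,0}$ and
$f\in\fl_{x,s}$. We allow the zero triple. Conjugating by $\sL_x$ we can
arrange that $h\in\fa_\BR$.

Put $\fm^j=[X_j,\fl^{j-1}]$. We have an orthogonal graded decomposition
$\fg\ppart=\fl\oplus\bigoplus_j\fm^j$. The operator $\ad X_j$ is
invertible on $\fm^j$, and $[\fl^j,\fm^j]\subset\fm^j$. For $x\in\CA$ set
$$\fm_x=\bigoplus_j\fm^j_{x,>r_j/2},\qquad V_x=\bigoplus_j\fm^j_{x,r_j/2}.$$

\begin{lem} \label{brackets} \hfill

\noindent{\em (1)} We have $[\fl_{x,\geq0},\fm_x]\subset\fm_x$,
$[\fl_{x,>0},V_x]\subset\fm_x$ and $[\fl_{x,0},V_x]\subset V_x$.

\smallskip
\noindent{\em (2)} We have $[V_x,V_x]\subset\fl_{x,\geq r_d}+\fm_x$ and
$[V_x+\fm_x,\fm_x]\subset\fl_{x,>r_d}+\fm_x$.

\smallskip
\noindent{\em (3)} The functional $X$ vanishes on $[\fl,\fl]$, on each
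$\fm^j$, and on $[V_x+\fm_x,\fm_x]$. The form
$\omega(a,b)=\langle X,[a,b]\rangle$ on $V_x$ is symplectic and
$\fl_{x,0}$-invariant.
\end{lem}

\begin{proof}
Part (1) holds because $\fl$ preserves each $\fm^j$. The element $X$ is
central in $\fl$, so it vanishes on $[\fl,\fl]$ and on $\fm^j$.

Let $a\in\fm^i$ and $b\in\fm^j$ be homogeneous, of degrees at least $r_i/2$
and $r_j/2$. If $i<j$, then $b\in\fl^i$, so $[a,b]$ lies in $\fm^i$ and has
degree $>r_i/2$. If $i=j$, then $[a,b]$ lies in $\fl^{j-1}$ and has degree
$\geq r_j$, with equality only if $a,b\in V_x$. This gives (2).

In the case $i=j$ the number $\langle X_k,[a,b]\rangle$ vanishes for $k<j$,
since $X_k$ centralizes $\fl^{j-1}$, and for $k>j$ by degree. For $k=j$ it
equals $\langle[X_j,a],b\rangle$. This is zero unless $a,b\in V_x$, and it is
a non-degenerate pairing on $\fm^j_{x,r_j/2}$.
\end{proof}

\subsection{Moving the point}
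Let $x\in\CA$, $0<s\leq r_d$ and $Y\in\fl_{x,-s}$. By Lemma \ref{brackets}
the pair
$$(\fl_{x,\geq s}+\fm_x,\ X+Y)$$
is a type. If it occurs, we say that {\it $Y$ occurs at $(x,s)$}. This
property is invariant under conjugation of $Y$ by $\sL_x$.

Fix $y\in\fa_\BR$ and $c\in\BR$, and let $(x',s')=(x+\ep y,s+\ep c)$. Here
and below $\ep>0$ is sufficiently small, depending on the other data. We
refer to the eigenvalues of $\ad y$ as $y$-weights, and indicate sums of
eigenspaces by superscripts. Then
\begin{equation} \label{near}
\fl_{x',\geq s'}=\fl_{x,>s}+\fl_{x,s}^{\,y\geq c},\qquad
\fm_{x'}=\fm_x+V_x^{y>0}.
\end{equation}

\begin{lem} \label{local}
Let $Y\in\fl_{x,-s}$ have $y$-weight $-c$, and let $E\subset\fl_{x,-s}$ be
the sum of the eigenspaces of $y$-weights $>-c$.

\smallskip
\noindent{\em (1)} If $s<r_d$ and an element of $Y+E$ occurs at $(x,s)$,
then $Y$ occurs at $(x',s')$.

\smallskip
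\noindent{\em (2)} If $s'\leq r_d$ and $Y$ occurs at $(x',s')$, then an
element of $Y+E$ occurs at $(x,s)$.
\end{lem}

\begin{proof}
Set $\fk=\fl_{x',\geq s'}+\fm_x$ and $\psi=(X+Y)|_\fk$. By \eqref{near},
$E$ is the annihilator of $\fk$ in $\fl_{x,-s}$. In both cases
$(\fk,\psi)$ occurs, by restriction. Part (2) follows by applying
Corollary \ref{extension} to $\fk'=\fl_{x,\geq s}+\fm_x$.

In case (1), Lemma \ref{brackets} shows that
$[\fk+V_x,\fk]\subset\ker\psi$. Since $s<r_d$, it also shows that
$[a,b]\in\fk$ and $\psi([a,b])=\omega(a,b)$ for $a,b\in V_x$. The subspace
$V_x^{y>0}$ is isotropic, so some extension of $\psi$ to $\fk+V_x^{y>0}$
occurs. Conjugation by $\exp(b)$, $b\in V_x$, changes this extension by
the functional $\pm\omega(b,\cdot)$ on $V_x^{y>0}$. Hence we can make it
vanish on $V_x^{y>0}$, and then it equals $X+Y$.
\end{proof}

\begin{cor} \label{propagate}
Assume that $Y$ occurs at $(x,s)$, where $s<r_d$.

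\smallskip
\noindent{\em (1)} If $Y$ is regular and $y\in\fa_\BR$ commutes with it, then
$Y$ occurs at $(x+y,s)$.

\smallskip
\noindent{\em (2)} If $(Y,h,f)$ is a graded $\mathfrak{sl}_2$-triple with
$h\in\fa_\BR$, then $Y$ occurs at $(x-uh/2,s+u)$ for all $u\geq0$ with
$s+u\leq r_d$.
\end{cor}

\begin{proof}
Take $c=0$ in the first case, and $y=-h/2$, $c=1$ in the second. Then $Y$
has $y$-weight $-c$. For every $b<0$ the operator $\ad Y$ maps $\fl^{y=b}$
onto $\fl^{y=b-c}$. In the second case this is a property of
$\mathfrak{sl}_2$-modules. In the first case the centralizer of $Y$ is
abelian and contains $y$, so $\ad Y$ is invertible on $\fl^{y=b}$.

Consider the set of $u\geq0$ such that $Y$ occurs at $(x+uy,s+uc)$. By
Lemma \ref{local}(1), together with a point $u$ satisfying $s+uc<r_d$ it
contains an interval to the right of $u$. Suppose that it contains an
interval to the left of $u$. By Lemma \ref{local}(2), applied to
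$(-y,-c)$, an element $Y+Y'$ occurs at $(x+uy,s+uc)$, where $Y'$ is a sum
of terms of $y$-weights $<-c$. By the above surjectivity, successive
conjugations by exponentials of elements of $\fl_{x+uy,0}^{\,y<0}$ remove
$Y'$. So our set contains $u$, and the assertion follows.
\end{proof}

The last lemma of this section does not involve $\CS$. It allows us to put
a regular element into a graded Kostant slice.

\begin{lem} \label{kostant}
Let $s\in\BR$, and let $Y\in\fl_{x,-s}$ be regular. After conjugating $Y$
by $\sL_x$, we can find $y\in\fa_\BR$ commuting with $Y$, and a principal
triple
$$e\in\fl_{x+y,-s},\qquad h\in\fl_{x+y,0},\qquad f\in\fl_{x+y,s}$$
of $\fl$, such that $[f,Y-e]=0$.
\end{lem}

\begin{proof}
Write $\theta=\theta_x$ and $\zeta=e^{-2\pi is}$, so that
$\theta\bar Y=\zeta\bar Y$. Let $C$ be the centralizer of $\bar Y$ in the
adjoint group of $\bar\fl$. It is connected and commutative. Let $\CK$ be
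the variety of principal triples $(e,h,f)$ in $\bar\fl$ such that
$[f,\bar Y-e]=0$. The adjoint group acts simply transitively on principal
triples, and a Kostant slice meets every regular orbit exactly once.
Hence $\CK$ is a $C$-torsor.

The map $\vartheta(e,h,f)=(\zeta^{-1}\theta e,\theta h,\zeta\theta f)$
preserves $\CK$ and is compatible with the action of $\theta$ on $C$. Choose
$k\in\CK$ and write $\vartheta(k)=c\cdot k$. Changing $k$ multiplies $c$ by
an arbitrary element of the form $\theta(c_1)c_1^{-1}$. Since $C$ is
connected and $\theta$ is semi-simple, we can arrange that $c$ lies in the
identity component of $C^\theta$.

Then $\vartheta^m(k)=c^m\cdot k$ for all $m\in\BZ$. The pair $(\theta,\zeta)$
generates a group with compact closure, and this closure acts on $\CK$. So
the powers of $c$ are bounded, and $c$ lies in the maximal compact torus
of the identity component of $C^\theta$. Thus $c=\exp(-2\pi i\ad\bar y)$,
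where $\bar y\in[\bar\fl,\bar\fl]^\theta$ commutes with $\bar Y$ and is
semi-simple with real eigenvalues.

Lift $\bar y$ to $y\in\fl_{x,0}$, and conjugate everything by $\sL_x$ so
that $y\in\fa_\BR$. The automorphism $\theta_{x+y}$ multiplies the members
of $k$ by $\zeta$, $1$ and $\zeta^{-1}$. Hence they lift to homogeneous
elements of the required degrees.
\end{proof}

\section{Descent to depth zero} \label{descent}

For a Levi datum and $x\in\CA$ set $\fk_x=\fl_{x,>0}+\fm_x$.

\begin{prop} \label{depth zero}
There are a Levi datum and a point $x\in\CA$ such that $(\fk_x,X)$ occurs.
\end{prop}

\subsection{Proof of Proposition \ref{depth zero}}
Call a Levi datum {\it admissible} if $(\fl_{x,>s}+\fm_x,X)$ occurs for some
$x\in\CA$ and $0\leq s<r_d$. The datum with $d=0$ is admissible, because our
modules are smooth. Suppose we are given an admissible datum.

\step1
There is a smallest possible $s$. Indeed, take a sequence $(x_m,s_m)$ with
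$s_m$ tending to the infimum $s$. Translating by $\Lambda$ and passing to a
subsequence, we may assume that $x_m\to x$. For large $m$ we have
$\fl_{x,>s}\subset\fl_{x_m,>s_m}$ and $\fm_x\subset\fm_{x_m}$. So
$(\fl_{x,>s}+\fm_x,X)$ occurs.

If $s=0$ we are done. Assuming that $s>0$, we will construct a longer
admissible datum.

\step2
By Corollary \ref{extension}, some $Y\in\fl_{x,-s}$ occurs at $(x,s)$. Let
$Y=Y_{ss}+Y_n$ be its Jordan decomposition. The graded Jacobson-Morozov
theorem in the centralizer of $Y_{ss}$ gives $h\in\fl_{x,0}$ with
$[h,Y_{ss}]=0$ and $[h,Y_n]=2Y_n$. After conjugation we have
$h\in\fa_\BR$. By Lemma \ref{local}(1) with $y=h$ and $c=0$, the element
$Y_{ss}$ occurs at $(x+\ep h,s)$.

So we may assume that $Y$ is semi-simple. It is non-zero by the minimality
of $s$, since $\fl_{x,\geq s}=\fl_{x,>s'}$ for $s'$ slightly less than $s$.
Conjugating by $\sL_x$, we arrange that $\fa$ contains a Cartan subalgebra
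of the centralizer of $Y$ in $\fl_{x,0}$. We obtain a new Levi datum, with
the base point $x$, by adding $X_{d+1}=Y$ and $r_{d+1}=s$.

\step3
Let us show that the new datum is admissible. We keep the notation $\fl$,
$\fm_x$ and $X$ for the old one. By Corollary \ref{extension}, a type
$$(\fl_{x,>s/2}+\fm_x,\ X+Y+Y'),\qquad Y'\in\fl_{x,>-s},$$
occurs. The group $\exp(\fl_{x,>0})$ preserves this subalgebra and fixes
$X$. Since $\ad Y$ is invertible on $\fm^{d+1}$, we can use this group to
remove the $\fm^{d+1}$-components of $Y'$, one degree at a time. Then
$Y'\in\fl^{d+1}_{x,>-s}$, and by restriction the type
$$\bigl(\fl^{d+1}_{x,\geq s}+\fm^{d+1}_{x,>s/2}+\fm_x,\ X+Y\bigr)$$
occurs. As $\fl^{d+1}_{x,\geq s}=\fl^{d+1}_{x,>s'}$ for some $s'<s$, this is
what we need.

\step4
The process terminates. The algebra $\bar\fl$ can decrease only finitely
many times. As long as it does not, each new element $X_{d+1}$ is central
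in $\fl$. The degrees in the center of $\fl$ do not depend on $x\in\CA$ and
form a discrete set, while the numbers $r_j>0$ strictly decrease. \qed

\section{Crossing walls at the critical level} \label{walk}

We fix a Levi datum as in Proposition \ref{depth zero}. The goal of this
section is the following.

\begin{prop} \label{regular nilpotent}
A regular nilpotent element of $\fl$ occurs at some $(x,s)$ with $s<r_d$.
\end{prop}

\subsection{The corrected action}
For $x\in\CA$ write $\fs_x=\fl_{x,0}$. The group
$H=\sL_x\cdot\exp(V_x+\fk_x)$ preserves the type $(\fk_x,X)$. By Lemma
\ref{brackets}, the corresponding algebra $\CU_x$ is the semi-direct product
of $U(\fs_x)$ and the Weyl algebra $\CD_x$ of $(V_x,\omega)$. Let
$\mu_x:\fs_x\to\CD_x$ be the homomorphism given by symmetrized quadratic
elements, so that $[\mu_x(a),b]=[a,b]$ for $b\in V_x$.

Let $B:\BR/\BZ\to\BR$ be the function with $B(0)=0$ and $B(s)=s-\frac12$ for
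$0<s<1$. Define a character of $\fs_x$ by
$$\delta_x(a)=\frac12\sum_{s\in\BR/\BZ}\Bigl(B(s)\on{Tr}(\ad a,\fl_{x,s})
+\sum_jB(s-r_j/2)\on{Tr}(\ad a,\fm^j_{x,s})\Bigr).$$
The sum is finite, and the traces depend only on $s$ modulo $\BZ$. Set
$$a^\natural_x=\sigma_x(a)-\mu_x(a)-\delta_x(a)\in\CU_x,\qquad a\in\fs_x.$$
These elements generate a subalgebra $U^\natural_x\simeq U(\fs_x)$, and
$\CU_x=U^\natural_x\otimes\CD_x$. This identification is
$\sL_x$-equivariant. The subgroup $\exp(V_x+\fk_x)$ acts trivially on
$U^\natural_x$.

Let $\nu\in\fa^*$. We say that a $(\fk_x,X)$-eigenvector {\it has parameter
$\nu$} if the center of $U^\natural_x$ acts on it as on the Verma module of
highest weight $\nu-\rho$. Here $\rho$ is the half-sum of the positive roots
of $\fs_x$, and the condition does not depend on the choice of positive
roots. We say that {\it $\nu$ occurs at $x$} if an object of $\CS$ contains
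such a non-zero vector.

Let $y\in\fa_\BR$. An element of $\mu_x(\fs_x^{y>0})$ is a sum of products of
two commuting elements of $V_x$, one of which lies in $V_x^{y>0}$. Hence
\begin{equation} \label{same action}
a^\natural_x\,v=av\quad\text{if } a\in\fs_x^{y>0}\text{ and }V_x^{y>0}v=0.
\end{equation}
Call $y$ {\it generic} if no non-zero weight of $\fa$ in $\fg$ vanishes on
it. In this case $\fb_y=\fa+\fs_x^{y>0}$ is a Borel subalgebra of $\fs_x$.
Let $\rho_y$ and $\rho'_y$ be the half-sums of the weights of $\fa$ in
$\fs_x^{y>0}$ and in $V_x^{y>0}$.

The next lemma is the only step in the proof of Theorem \ref{generic} that
depends on the value of the level.

\begin{lem} \label{critical}
Let $y$ be generic and $x'=x+\ep y$. For a $(\fk_x,X)$-eigenvector $v$ the
following conditions are equivalent.

\smallskip
\noindent{\em (a)} It is a $(\fk_{x'},X)$-eigenvector with parameter $\nu$.

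\smallskip
\noindent{\em (b)} It is killed by $V_x^{y>0}$, and for $U^\natural_x$ it is a
$\fb_y$-highest weight vector of weight $\nu-\rho_y$.
\end{lem}

\begin{proof}
We have $\fk_{x'}=\fk_x+\fs_x^{y>0}+V_x^{y>0}$, and $X$ vanishes on the last
two summands. Moreover, $\fs_{x'}=\fa$, and $\fa$ acts trivially on
$V_{x'}$, so that $\mu_{x'}=0$. By \eqref{same action}, it remains to show
that if $V_x^{y>0}v=0$, then
\begin{equation} \label{shift}
h^\natural_{x'}\,v=\bigl(h^\natural_x+\rho_y(h)\bigr)v,\qquad h\in\fa.
\end{equation}

Let $p\in V_x^{y>0}$ have weight $\beta$, and let $q$ be the dual basis
vector, with $[p,q]=1$. This pair contributes $-\frac12\beta(h)(pq+qp)$ to
$\mu_x(h)$. Therefore
$$\mu_x(h)v=-\rho'_y(h)v.$$

When we pass from $x$ to $x'$, the degree of a homogeneous vector of weight
$\beta$ increases by $\ep\beta(y)$. The corresponding value of $B$ increases
by the same amount, unless the vector lies in $\fs_x$ or $V_x$ up to a power
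of $t$. In that case it increases by
$\ep\beta(y)-\frac12\on{sgn}\beta(y)$. The sum defining $\delta_x$ runs over a
basis of $\fg$, and the weights of $\fs_x$ and $V_x$ are symmetric about
zero. Hence
$$\delta_{x'}(h)=\delta_x(h)+\tfrac12(\ep y,h)-\rho_y(h)-\rho'_y(h).$$

Finally, \eqref{splitting} gives
$\sigma_{x'}(h)=\sigma_x(h)+\frac12(\ep y,h)$. The two terms linear in $\ep$
cancel, and we obtain \eqref{shift}.
\end{proof}

\subsection{A digression} \label{finite}
We recall three facts about a connected reductive group $\sL$ with the Lie
algebra $\fs$ and a Borel subalgebra $\fb_\fs=\fa\oplus\fn_\fs$. Let $U_\nu$
be the quotient of $U(\fs)$ by the central character with parameter $\nu$.
Let $N$ be an $\sL$-equivariant right $U_\nu$-module, and let $\one\in N$ be
a non-zero invariant vector. Such a module is a union of Harish-Chandra
bimodules, and $\one$ defines a non-zero map of bimodules $U_\nu\to N$.

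\medskip
\noindent{\bf 1.} Assume that $\langle\nu,\check\beta\rangle\notin\BZ_{<0}$ for
all positive roots $\beta$. Then the image of $\one$ in
$N\otimes_{U(\fb_\fs)}\BC_{\nu-\rho}$ is non-zero. Indeed, tensoring with the
Verma module of highest weight $\nu-\rho$ is a faithful functor on
Harish-Chandra bimodules with this right central character (\cite{BG},
Theorem 5.9).

\medskip
\noindent{\bf 2.} Assume that $U_\nu\to N$ is injective, and let $\eta$ be a
non-degenerate character of $\fn_\fs$. Then the image of $\one$ in
$N\otimes_{U(\fn_\fs)}\BC_\eta$ is non-zero. Indeed, this tensor product is an
exact functor on Harish-Chandra bimodules (\cite{BF}, Lemma 4; see also
\cite{Gi}, Sect.~4), and it does not kill $U_\nu$ \cite{Ko2}.

\medskip
\noindent{\bf 3.} Assume that $\langle\nu,\check\beta\rangle\notin\BZ_{>0}$ for
all positive roots $\beta$. Then the Verma module of highest weight
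$\nu-\rho$ is irreducible, and it is a faithful $U_\nu$-module (\cite{Di},
7.6.24 and 8.4.3).

\begin{lem} \label{new vectors}
Let $v\neq0$ be a $(\fk_x,X)$-eigenvector with parameter $\nu$ in an object of
$\CS$, and let $y\in\fa_\BR$.

\smallskip
\noindent{\em (1)} Assume that $y$ is generic, and that
$\langle\nu,\check\beta\rangle\notin\BZ_{<0}$ for all roots $\beta$ of
$\fs_x^{y>0}$. Then $\nu$ occurs at $x+\ep y$.

\smallskip
\noindent{\em (2)} Assume that $y$ is regular in $\fs_x$, and that
$U^\natural_xv$ is a faithful $U_\nu$-module. Let $\eta$ be a non-degenerate
character of $\fs_x^{y>0}$. Then an object of $\CS$ contains a non-zero
$(\fk_x,X)$-eigenvector that is killed by $V_x^{y>0}$, and on which
$\fs_x^{y>0}$ acts by $\eta$.
\end{lem}

\begin{proof}
Let $N$ be the module of Lemma \ref{bimodule}. It is an $\sL_x$-equivariant
right $U^\natural_x$-module. The center of $U^\natural_x$ is central in
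$\CU_x$, so it acts on $\one$, and hence on $N$, with parameter $\nu$. In case
(2) the map $U_\nu\to N$ is injective, since $U^\natural_xv\subset\CU_xv$.

Let $N'$ be the tensor product of Sect.~\ref{finite}({\bf 1}) in the first
case, and that of Sect.~\ref{finite}({\bf 2}) in the second. It is a non-zero
quotient of $N$. The image of $\one$ in $N'$ is an eigenvector of
$(\fb_y)^\natural_x$ with the character $\nu-\rho_y$, or of
$(\fs_x^{y>0})^\natural_x$ with the character $\eta$, respectively.

The right action of $\CD_x$ descends to $N'$. Apply Sect.~\ref{schur} to
$R=\on{Sym}(V_x^{y>0})$. We obtain a vector with the same properties, on
which $V_x^{y>0}$ acts by a linear functional. Twisting by $\exp(b)$ for a
suitable $b\in V_x$ makes this functional zero, and does not affect the
action of $U^\natural_x$. Now (1) follows from Lemma \ref{critical}, and (2)
from \eqref{same action}.
\end{proof}

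\subsection{Proof of Proposition \ref{regular nilpotent}} \hfill

\step1
Let $x$ be a point at which $(\fk_x,X)$ occurs. Applying Sect.~\ref{schur}
to the center of $U^\natural_x$, we find that some $\nu$ occurs at $x$.

Identify $\fa^*$ with $\fa$ by the Killing form. Let $\Omega\subset\fa_\BR$ be
the set of $y$ such that $\beta(y)>0$ for every weight $\beta$ of $\fa$ in
$\fg$ with $\on{Re}(\nu,\beta)>0$. This is an open cone, and it contains
$\on{Re}\nu$. For $y\in\Omega$ we have
\begin{equation} \label{dominant}
\beta(y)>0\ \Longrightarrow\ \on{Re}(\nu,\beta)\geq0.
\end{equation}

\step2
Let $y\in\Omega$ be generic. We claim that $\nu$ occurs at $x+uy$ for all
$u\geq0$. If it occurs for some $u$, then it occurs on an interval to the
right of $u$, by \eqref{dominant} and Lemma \ref{new vectors}(1). If it occurs
on an interval to the left of $u$, then it occurs for $u$, by Lemma
\ref{critical} applied to $-y$. This proves the claim.

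\step3
Call a point $z\in\CA$ {\it special} if $\fs_z$ contains a principal triple of
$\fl$. Such points exist. Indeed, the centralizer of $\fa$ in $\bar\fl$ is
reductive, and $\theta_x$ has no fixed vectors in its derived algebra. So this
centralizer is abelian \cite{BM}, and $\fa$ contains a regular element of
$\fl$. We apply Lemma \ref{kostant} to it, with $s=0$.

The set of special points is invariant under $\Lambda$. Hence we can choose a
special point $z$ such that $y=z-x$ is a generic element of $\Omega$. By Step
2, $\nu$ occurs at $z-\ep y$. By Lemma \ref{critical}, we obtain a
$(\fk_z,X)$-eigenvector $v$ that is a $\fb_{-y}$-highest weight vector of
weight $\nu-\rho_{-y}$ for $U^\natural_z$. By \eqref{dominant}, all roots
$\beta$ of $\fb_{-y}$ satisfy $\on{Re}(\nu,\beta)\leq0$. By
Sect.~\ref{finite}({\bf 3}), the module $U^\natural_zv$ is an irreducible
Verma module, and it is faithful over $U_\nu$.

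\step4
Choose positive roots for $\fs_z$. Let $y_0$ be the half-sum of the positive
coroots, and let $e$ be a sum of non-zero negative simple root vectors. The
element $e$ lies in the open orbit of the nilpotent cone of $\fs_z$. Since $z$
is special and regularity is an open condition, $e$ is regular in $\fl$.

Pairing with $e$ is a non-degenerate character $\eta$ of $\fs_z^{y_0>0}$. For
$z'=z+\ep y_0$ we have $e\in\fl_{z',-\ep}$ and
$$\fl_{z',\geq\ep}+\fm_{z'}=\fk_z+\fs_z^{y_0>0}+V_z^{y_0>0}.$$
Lemma \ref{new vectors}(2) now says that $e$ occurs at $(z',\ep)$. \qed

\section{From depth zero to the Whittaker model} \label{ascent}

We can now finish the proof of Theorem \ref{generic}.

\subsection{Removing the Levi datum}
We claim that the conclusion of Proposition \ref{regular nilpotent} passes
from a Levi datum with $d>0$ to the datum obtained by deleting $X_d$.

Let a regular nilpotent element $e$ of $\fl^d$ occur at $(x,s)$, where
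$s<r_d$. Conjugating $e$ by $\sL_x$ and using Corollary \ref{propagate}(2), we
may move to a point with $s=r_d$. The subalgebra $\fl^d_{x,\geq r_d}+\fm_x$
contains
$$\fl^{d-1}_{x,\geq r_d}+\bigoplus_{j<d}\fm^j_{x,>r_j/2}.$$
So for the shorter datum the element $Y=X_d+e$ occurs at $(x,r_d)$. It is
regular in $\fl^{d-1}$, and $r_d<r_{d-1}$.

We now work with the shorter datum. By Lemma \ref{kostant} and Corollary
\ref{propagate}(1), after conjugating $Y$ and moving $x$ we may assume that
$Y=e'+Y'$, where $(e',h',f')$ is a graded principal triple and $[f',Y']=0$.
Conjugating once more, we arrange that $h'\in\fa_\BR$. For $y=-h'/2$ the
element $e'$ has $y$-weight $-1$, and the components of $Y'$ have
non-negative $y$-weights. By Lemma \ref{local}(1), the element $e'$ occurs at
$(x+\ep y,r_d+\ep)$. This proves the claim.

\subsection{}
By induction we arrive at the case $d=0$. Thus a type $(\fg_{x,\geq s},e)$
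occurs, where $e\in\fg_{x,-s}$ is a regular nilpotent element. We may assume
that it is part of a graded triple with $h\in\fh_\BR$.

Let $n\geq s+1$ be an integer. By Corollary \ref{propagate}(2), the type
$(\fg_{\cla,\geq n-1},e)$ occurs, where $\cla=x-(n-1-s)h/2$. The element
$\bar e$ has non-zero components in all the simple root spaces of the chamber
defined by $h$. Since the degree of $e$ is an integer, these roots take
integer values on $\cla$, so $\cla$ is a coweight.

Conjugation by $t^{\cla}$, followed by an element of $G$, transforms our type
into $(t^{n-1}\fg[[t]],\psi_n)$. We replace $\CS$ by the corresponding twist,
so that the latter type occurs.

\subsection{End of the proof of Theorem \ref{generic}}
Let $x=\ep\crho$ and $s=n-1+\ep$. Then $\psi_n\in\fg_{x,-s}$ and
$\fg_{x,\geq s}=t^{n-1}\fn+t^n\fg[[t]]$. For $0<a\leq s$ consider the
subalgebra
$$\fk^a=\bigl(\fn[[t]]\cap\fg_{x,\geq a}\bigr)+\fg_{x,\geq s}\subset\fw_n.$$
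The type $(\fk^s,\psi_n)$ occurs by restriction. We show that
$(\fk^a,\psi_n)$ occurs by descending induction on the degrees $a$ present in
$\fn[[t]]$.

By the induction hypothesis and Corollary \ref{extension}, a type
$(\fk^a,\psi)$ occurs, where $\psi$ may differ from $\psi_n$ only in the degree
$a<s$. For $b\in\fg_{x,s-a}$ we have $[b,\fk^a]\subset\fg_{x,\geq s}$. So
conjugation by $\exp(b)$ preserves $\fk^a$. It changes $\psi$ only in the degree
$a$, by the functional
$$u\mapsto\pm\langle b,[u,\psi_n]\rangle,\qquad u\in\fn[[t]]\cap\fg_{x,a}.$$
Since $\ad p_{-1}$ is injective on $\fn$, every functional has this form. Hence
we can arrange that $\psi=\psi_n$.

For the smallest $a$ we have $\fk^a=\fw_n$. Thus $(\fw_n,\psi_n)$ occurs, and
the corresponding eigenvector generates a non-zero quotient of $\CW_n$. This
proves Theorem \ref{generic}, and with it Theorems \ref{irred} and \ref{prim}.
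\qed

\end{document}
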